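# Lipschitz self-maps of mapping class groups with bounded fibres are quasi-isometries

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a Lipschitz map with bounded fibres between mapping class groups is a quasi-isometry, provided the target surface has complexity at least 2 and at most that of the source. In particular, mapping class groups are coarsely co-Hopfian. The quasi-isometric rigidity theorem remains true when the quasi-isometry is replaced by two unrelated Lipschitz maps with bounded fibres, one in each direction.

## 1. Introduction

Let $S=S_{g,n}$ be the connected oriented surface of genus $g$ with $n$ punctures. Its complexity is $\xi(S)=3g-3+n$. We give the extended mapping class group $\mathrm{Mod}^\pm(S)$ a left-invariant word metric.

A map between finitely generated groups, or between vertex sets of graphs of bounded degree, is **$(L,N)$-regular** if it is $L$-Lipschitz and every point has at most $N$ preimages [BST]. We have
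$$\text{quasi-isometry}\Rightarrow\text{quasi-isometric embedding}\Rightarrow\text{coarse embedding}\Rightarrow\text{regular map},$$
and in general no arrow can be reversed. For example, the inclusion of a finitely generated subgroup is regular however distorted it is, and so is the fold $n\mapsto|n|$ of $\mathbb Z$.

### Previous results

- Hamenstädt [Ha, Theorem A] and Behrstock–Kleiner–Minsky–Mosher [BKMM] proved quasi-isometric rigidity: for $\xi(S)\ge2$, a group quasi-isometric to $\mathrm{Mod}(S)$ agrees with it up to finite index and finite kernel. Mosher and Whyte had treated once-punctured surfaces. By [BKMM], self-quasi-isometries are close to left translations if $S\ne S_{1,2}$.
- The strongest geometric rigidity theorem I know is Bowditch's [Bo1]. If $\xi(S)=\xi(\Sigma)\ge4$, then every *quasi-isometric embedding* between the two mapping class groups is close to a map induced by a homeomorphism.
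- For *coarse embeddings*, Hagen and Sisto [HS] showed that $\lceil\xi/2\rceil$ is the maximal number of factors of a coarsely embedded product of non-abelian free groups. This obstructs some embeddings. They leave open whether $\mathrm{Mod}(S_{g-1,3})$ coarsely embeds in $\mathrm{Mod}(S_{g,0})$.
- There are co-Hopf theorems for homomorphisms (Ivanov–McCarthy [IM]) and for measurable embeddings (Gurieva [Gu]). The latter requires an invariant measure, which a coarse embedding of a non-amenable group does not in general provide.

### New results

**Theorem 1.** *Let $2\le\xi(\Sigma)\le\xi(S)$, and let $f:\mathrm{Mod}^\pm(S)\to\mathrm{Mod}^\pm(\Sigma)$ be $(L,N)$-regular. Then:*

1. *The curve complexes of $S$ and $\Sigma$ are isomorphic. Hence $S\cong\Sigma$, or $\{S,\Sigma\}$ is $\{S_{0,5},S_{1,2}\}$ or $\{S_{0,6},S_{2,0}\}$.*
2. *The map $f$ is a quasi-isometry, with constants depending only on $S,\Sigma,L,N$.*
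3. *If $S=\Sigma\ne S_{1,2}$, there is $g\in\mathrm{Mod}^\pm(S)$ with $d(f(x),gx)\le D(S,L,N)$ for all $x$.*

Thus the lower distance bound in Bowditch's theorem can be replaced by a bound on the size of the fibres. Complexities 2 and 3 are also covered. We deduce the following strengthening of Hamenstädt's Theorem A.

**Theorem 2.** *Let $\xi(S)\ge2$ and let $\Gamma$ be a finitely generated group. Suppose there are regular maps $\mathrm{Mod}(S)\to\Gamma$ and $\Gamma\to\mathrm{Mod}(S)$. Then $\Gamma$ is quasi-isometric to $\mathrm{Mod}(S)$. Hence a finite index subgroup of $\Gamma$ has a homomorphism to $\mathrm{Mod}(S)$ with finite kernel and finite index image.*

The next statements are immediate from Theorem 1. The second answers the question of Hagen and Sisto.

**Corollary 3.** *If $\xi(S)\ge2$, there is no regular map, and so no coarse embedding, from $\mathrm{Mod}(S)$ into any of its subgroups of infinite index. If $g\ge2$, there is none from $\mathrm{Mod}(S_{g-1,3})$ to $\mathrm{Mod}(S_{g,0})$.*

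The hypotheses of Theorem 1 are needed. In complexity 1 the groups are virtually free. If the complexity may increase by one, there is a quasi-isometric embedding $\mathrm{Mod}(S_{g-1,2})\to\mathrm{Mod}(S_{g,0})$; see [HS]. Finite fibres do not suffice, as the map $x\mapsto T_a^{|x|}$ shows, where $T_a$ is a Dehn twist.

### Method

The known proofs study images of maximal flats in asymptotic cones. A regular map could a priori collapse these flats. We instead restrict $f$ to a product of $\lceil\xi/2\rceil$ trees and project to the pants graph. This point of view, and a version of Lemma 6, appear in [HS].

There are three new steps.

1. On a product of *random sparse subtrees*, the map becomes bilipschitz in the asymptotic cone. A theorem of Bowditch then applies (§3).
2. Nested walls turn this asymptotic information into uniform bounds (§4).
3. Polynomial volume counts force Dehn twist lines to map to Dehn twist lines (§5).

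We conclude with rigidity of the curve complex, following Ivanov's strategy. Our walls resemble the curtains of [PSZ]. Decompositions into as many non-annular subsurfaces as possible are also used in [BF], [Ki] and [Gu].

## 2. Background and two counting lemmas

Constants may depend on the surfaces, the word metrics, the positive integers $L,N$, and any curves that have been fixed. They never depend on the map under study or on points of the groups, unless we say so.

### Surfaces

Curves are essential, simple, and taken up to isotopy. A *domain* is either an annulus about a curve, which we identify with the curve, or a complementary component of a possibly empty multicurve that is not a pair of pants. Two domains are *disjoint* if they are distinct and can be realised disjointly. Thus the boundary curves of $Y$ are disjoint from $Y$. A curve *inside* $Y$ is non-peripheral in $Y$. Distinct domains that are not disjoint are nested or overlap.

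Let $Z$ be a connected surface of negative Euler characteristic, and put $k(Z)=\lceil\xi(Z)/2\rceil$. For a multicurve $\sigma$, the complexities of the components of $Z\setminus\sigma$ sum to $\xi(Z)-|\sigma|$. Call $\sigma$ **efficient** if $Z\setminus\sigma$ consists of $k(Z)$ components of complexity one, called its **pieces**, and some pairs of pants. Call a curve **odd** if it separates $Z$ into two surfaces of odd complexity.

**Lemma 4.** *Write $\xi=\xi(Z)$ and $k=k(Z)$.*

*(a) Efficient multicurves exist, and there are at most $k$ pairwise disjoint non-annular domains.*

*(b) Let $V_1,\dots,V_k$ be pairwise disjoint non-annular domains. The domains disjoint from all the $V_i$ form a multicurve with at most $\xi-k$ curves. If equality holds, this multicurve is efficient with pieces $V_i$.*

*(c) If $\xi$ is even, every curve belongs to an efficient multicurve.*

*(d) Let $\xi\ge3$ be odd. If $\sigma$ is efficient, then all components of $Z\setminus\sigma$ are pieces and the dual graph is a tree. The curves of $\sigma$ are odd, and curves inside its pieces are not. Every odd curve belongs to an efficient multicurve, and every other curve lies inside a piece of one.*

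*Proof.* (a) For $\xi\le1$ take the empty multicurve, and for $\xi=2$ take any curve. For $\xi\ge3$, cut off a one-holed torus or a thrice-punctured disc and use induction. The boundaries of $j$ disjoint non-annular domains contain at least $j-1$ curves, so $\xi\ge2j-1$.

(b) By (a), these domains are annuli. Two of them that crossed would fill a further non-annular domain disjoint from all the $V_i$. So they form a multicurve. It contains each $\partial V_i$, so the $V_i$ are among its complementary components. Now sum complexities.

(c) Exactly one component of the complement of a curve $a$ has odd complexity. Adjoin to $a$ efficient multicurves of the components.

(d) Here $|\sigma|=k-1$, and the dual graph is connected with at least $k$ vertices. So it is a tree with exactly $k$ vertices. A connected union of $j$ pieces has complexity $2j-1$, so the curves of $\sigma$ are odd. A separating curve inside a piece has on each side a pair of pants with some surfaces of odd complexity attached, each along one curve. Both sides then have even complexity.

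An odd curve is treated as in (c). For any other curve $a$, it suffices to find a domain of complexity one containing $a$ whose complementary components have odd complexity and are each attached along one curve. We then adjoin to its boundary efficient multicurves of those components.

If $a$ is non-separating, take a one-holed torus. Otherwise both sides of $a$ have even complexity, and we take the union of two pairs of pants adjacent to $a$, one on each side. If the side is a pair of pants, take it. If not, and it contains a puncture of $Z$, take a pair of pants containing one such puncture. In the remaining case the side has even genus $h\ge2$, and we take a pair of pants cutting it into parts of genus $1$ and $h-1$. ∎

### Results we quote

From now on $G=\mathrm{Mod}^\pm(\Sigma)$, with word metric $d$, and $k=k(\Sigma)$. Fix a complete clean marking $\mu$. Let $d_P(x,y)$ be the distance in the pants graph between the bases of $x\mu$ and $y\mu$.

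For a domain $Y$ with curve graph $\mathcal C(Y)$, let $\pi_Y(x)$ be a vertex in the subsurface projection of $x\mu$, chosen $G$-equivariantly. Let $d_Y(x,y)$ be the distance between $\pi_Y(x)$ and $\pi_Y(y)$. If $Y'$ overlaps $Y$ or is properly nested in $Y$, let $\rho^{Y'}_Y$ be a vertex in the projection of $\partial Y'$ to $Y$. Write $(v|w)_p$ for the Gromov product. Put $[t]_B=t$ if $t\ge B$, and $[t]_B=0$ otherwise.

The following hold for some $K=K(\Sigma)\ge1$.

**(F1)** [MM1, MM2] The graphs $\mathcal C(Y)$ are uniformly hyperbolic, and the annular ones are uniformly quasi-isometric to $\mathbb Z$. Also $d_Y\le Kd$ and $d_P\le Kd$.

**(F2)** [MM2, Theorem 6.12 and §8] For every $B\ge K$, up to additive and multiplicative constants depending on $B$,
$$d\asymp\sum_Y[d_Y]_B,\qquad d_P\asymp\sum_{Y\text{ non-annular}}[d_Y]_B .$$

**(F3)** [Be, MM2] If $Y$ and $Y'$ overlap, then for each $x$, either $\pi_Y(x)$ is within $K$ of $\rho^{Y'}_Y$, or $\pi_{Y'}(x)$ is within $K$ of $\rho^Y_{Y'}$. If $Y'$ is properly nested in $Y$ and a geodesic from $\pi_Y(x)$ to $\pi_Y(y)$ avoids the $K$-ball about $\rho^{Y'}_Y$, then $d_{Y'}(x,y)\le K$.

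**(F4)** (Resolutions of hierarchies [MM2, §§5, 6, 8].) The markings $x\mu$ and $y\mu$ are joined by a sequence of complete clean markings with at most $Kd(x,y)$ steps. Each step has length at most $K$ in the marking graph, and the base changes in at most $Kd_P(x,y)+K$ steps.

**(F5)** [BM, Bo1, Bo2] There is a map $m:G^3\to G$, coarsely Lipschitz for $d$ and for $d_P$, such that for all $Y$
$$\bigl|d_Y(x,m(x,y,z))-(\pi_Yy\,|\,\pi_Yz)_{\pi_Yx}\bigr|\le K.$$
It is a coarse median of rank $k$ on $(G,d_P)$. Every asymptotic cone of $(G,d_P)$ has a bilipschitz equivalent complete median metric of rank at most $k$, whose median is the limit of $m$.

**(F6)** (Bowditch [Bo1, §4].) Consider a product of $k$ complete $\mathbb R$-trees in each of which every point has valence at least 3. Every continuous injection with closed image from this product to a complete connected median metric space of rank at most $k$ preserves medians.

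### Counting

**Lemma 5.** *For each $B$ there is $C$ such that, for every $x\in G$ and every set $\Phi$ of $j\le\xi(\Sigma)$ annuli,*
$$\#\{y: d(x,y)\le r,\ d_Y(x,y)\le B\text{ for all }Y\notin\Phi\}\le C(1+r)^j .$$

*Proof.* By (F1), the projection of this set to each annulus of $\Phi$ is covered by $O(1+r)$ sets of uniformly bounded diameter. Two points that project into the same $j$ sets are at bounded distance, by (F2). ∎

**Lemma 6.** *For each $\delta>0$ there are $\varepsilon>0$ and $C$ such that, for all $x$ and $r$,*
$$\#\{y: d(x,y)\le r,\ d_P(x,y)\le\varepsilon r\}\le Ce^{\delta r}.$$

*Proof.* Cut the sequence in (F4) after each step that changes the base. This gives $q\le K\varepsilon r+K+1$ stretches of total length at most $Kr$.

Before the last step of a stretch of length $\ell$, only the twisting numbers change, each by $O(\ell)$. So, given the first marking of the stretch, there are at most $C_1(1+\ell)^{\xi(\Sigma)}$ choices for its last marking, for some $C_1\ge2$. Put
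$$Q=\sum_{\ell\ge0}C_1(1+\ell)^{\xi(\Sigma)}e^{-\delta\ell/(2K)}<\infty .$$
The number of possible markings $y\mu$ is at most $e^{\delta r/2}\sum_{q\le K\varepsilon r+K+1}Q^q$. Choose $\varepsilon$ with $K\varepsilon\log Q\le\delta/2$, and use that $\mu$ has finite stabiliser. ∎

## 3. Random sparse subtrees

Let $\mathbb B$ be the rooted binary tree of finite words in $\{0,1\}$. Let $A$ be the rooted tree in which the root $o$ has three children, each vertex whose depth is a positive perfect square has two children, and every other vertex has one child.

Give $A^k$ and $\mathbb B^k$ the maximum metric. We also write $o$ for the root of $A^k$, and $|a|=d(o,a)$. The ball of radius $r$ about $o$ in $A^k$ has $e^{O(1+\sqrt r)}$ points.

Label the edges of each of the $k$ factors of $A^k$ with independent fair bits. Reading the labels from the root gives a random 1-Lipschitz map $\iota:A^k\to\mathbb B^k$. It acts coordinatewise and preserves the roots.

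Given constants $L,\varepsilon,s_0$, call $u:A^k\to G$ **tame** if it is $L$-Lipschitz for $d$ and
$$d_P(u(a),u(b))\ge\varepsilon\,d(a,b)\quad\text{whenever}\quad d(a,b)\ge s_0+\max(|a|,|b|)^{3/4}.$$

**Lemma 7.** *Given $L,N$, there are $\varepsilon,s_0>0$ such that, for each $(L,N)$-regular $F:\mathbb B^k\to G$, the map $F\circ\iota$ is tame with probability at least $9/10$.*

*Proof.* Take $\varepsilon$ and $C$ from Lemma 6 with $\delta=(\log2)/(4L)$. Let $d(a,b)=s>0$, and choose $i$ with $d(a_i,b_i)=s$. After exchanging $a$ and $b$ if necessary, at least $s/2$ edges of $[o,b_i]$ are not in $[o,a_i]$.

Condition on all the other bits. Then $\iota(a)$ is determined, and $\iota(b)$ is uniformly distributed on at least $2^{s/2}$ points. We always have $d(F\iota a,F\iota b)\le Ls$. By Lemma 6,
$$\Pr\bigl[d_P(F\iota a,F\iota b)<\varepsilon s\bigr]\le NC\,2^{s/4}\,2^{-s/2}=NC\,2^{-s/4}.$$
Sum over pairs according to $r=\max(|a|,|b|)$. The probability that $F\circ\iota$ is not tame is at most
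$$NC\,2^{-s_0/4}\sum_{r\ge0}e^{O(1+\sqrt r)}\,2^{-r^{3/4}/4}.$$
The series converges, so a large $s_0$ works. ∎

Until the end of §4, fix $L,\varepsilon,s_0$. We write $m$ also for the coordinatewise median of $A^k$.

**Lemma 8.** *As $r\to\infty$, uniformly over tame maps $u$ and points with $|a|,|b|,|c|\le r$,*
$$d_P\bigl(u(m(a,b,c)),\,m(u(a),u(b),u(c))\bigr)=o(r).$$

*Proof.* Otherwise there are $r_n\to\infty$, tame maps $u_n$, and triples for which the error is at least a fixed positive multiple of $r_n$. Take asymptotic cones with scales $r_n$ and base points $o$ and $u_n(o)$.

The cone $\mathcal A$ of $A$ is a complete $\mathbb R$-tree. A vertex at depth $O(r_n)$ has four descendants of equal depth within distance $O(\sqrt{r_n})$, and descending rays from these are disjoint. So every point of $\mathcal A$ has valence at least four.

By tameness, the $u_n$ converge to a bilipschitz embedding of $\mathcal A^k$ in the cone of $(G,d_P)$. Its image is complete, hence closed. By (F5) and (F6) it preserves medians. This contradicts the choice of the triples. ∎

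## 4. Walls

For $a\in A$, let $a^{(i)}\in A^k$ have $i$-th coordinate $a$ and all other coordinates $o$. Two maps $u,v:A^k\to G$ are **$i$-parallel** if
$$\sup_{a\in A}d\bigl(u(a^{(i)}),v(a^{(i)})\bigr)<\infty .$$
This section proves the following proposition. Its point is that $D$ does not depend on the value of this supremum.

**Proposition 9.** *There is $D$ with the following property. To each tame $u$ one can assign pairwise disjoint non-annular domains $V_1(u),\dots,V_k(u)$ such that, if $v$ is tame and $i$-parallel to $u$, then*
$$d_Y(u(o),v(o))\le D\quad\text{for every domain $Y$ not disjoint from }V_i(u).$$

### Crossing and nesting

A **wall** with domain $Y$ is a function $h(v)=(v|q)_p-t$ on $\mathcal C(Y)$, where $p,q\in\mathcal C(Y)$ and $t\in\mathbb R$. It is 1-Lipschitz. The functions $-h$ and $h+\text{constant}$ are also walls.

For $x\in G$ write $h(x)=h(\pi_Yx)$. This function on $G$ is $K$-Lipschitz. The **bisector** of $(x,y)$ in $Y$ is the wall with $p=\pi_Yx$, $q=\pi_Yy$ and $t=d_Y(x,y)/2$.

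Approximating four points of a hyperbolic space by a tree gives a uniform $\kappa$ with two properties.

- (i) On a geodesic $[v,w]$, the values of $h$ lie within $\kappa$ of the interval between $h(v)$ and $h(w)$.
- (ii) If $h(v)<-\kappa$ and $h(w)>\kappa$, then $[v,w]$ passes within $\kappa$ of the zero of $h$ on $[p,q]$.

Fix $M>K+2\kappa$. Two walls $h,h'$ **cross** if all four sets $\{\pm h\ge M\}\cap\{\pm h'\ge M\}\subset G$ are non-empty. For $B\ge0$, write $h\prec_Bh'$ if no point of $G$ has both $h\le B$ and $h'\ge-B$. This relation is transitive.

**Lemma 10.** *Suppose the domains of $h$ and $h'$ are not disjoint.*

*(a) The walls do not cross.*

*(b) Let $B\ge2M$. Suppose $(h,h')$ takes each of the sign patterns $(-,-)$, $(+,-)$, $(+,+)$ at some point where $|h|,|h'|\ge B$. Then $h\prec_{B-2M}h'$.*

*Proof.* (a) Let the domains be $Y$ and $Y'$.

Suppose they overlap. After changing signs, $h(\rho^{Y'}_Y)\le0$ and $h'(\rho^Y_{Y'})\le0$. By (F3), no point has both $h\ge M$ and $h'\ge M$.

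Suppose $Y'$ is properly nested in $Y$. We may assume $h(\rho^{Y'}_Y)\le0$. By (i), a geodesic between points of $\{h\ge M\}$ stays at distance at least $M-\kappa$ from $\rho^{Y'}_Y$. By (F3), $h'$ varies by at most $K$ on $\{h\ge M\}$, so the walls do not cross. The opposite nesting is symmetric.

Suppose $Y=Y'$. We may assume that $h'$ takes both signs. Let $z$ be its zero on its defining geodesic. We may assume $h(z)\le0$. Geodesics between points of $\{h\ge M\}$ stay more than $\kappa$ from $z$. By (ii), this set cannot meet both $\{h'\ge M\}$ and $\{h'\le-M\}$.

(b) Apply (a) to $h-(B-M)$ and $h'+(B-M)$. Three of the four sets are non-empty. So the fourth, $\{h\le B-2M\}\cap\{h'\ge2M-B\}$, is empty. ∎

Part (a) and Lemma 4(a) give the following.

$(\ast)$ *Suppose $h$ and $h'$ each cross every member of a family of $k-1$ pairwise crossing walls, and all these walls have non-annular domains. Then the domains of $h$ and $h'$ are not disjoint.*

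### Walls at each scale

Fix three rays from $o$ in $A$ with distinct first edges, indexed by $\alpha\in\{1,2,3\}$. Let $p_{\alpha,j}$ be the vertex at depth $2^j$ on ray $\alpha$. Put
$$\Lambda_j=\{o\}\cup\{p_{\alpha,s}:\alpha\in\{1,2,3\},\ j-1\le s\le j+1\}.$$
A **$(u;i,\alpha,j)$-wall** is a wall $h$ with non-annular domain such that, for all $a\in\Lambda_j^k$,
$$h(u(a))\ge10M\ \text{ if }a_i\in\{p_{\alpha,j},p_{\alpha,j+1}\},\qquad h(u(a))\le-10M\ \text{ otherwise.}$$
Two such walls with the same $u,j$ and different $i$ cross.

**Lemma 11.** *There is $j_0$ such that $(u;i,\alpha,j)$-walls exist for all tame $u$, all $i,\alpha$, and all $j\ge j_0$. If $u,v$ are tame and $i$-parallel, then for all sufficiently large $j$, depending on $u$ and $v$, some wall is both a $(u;i,\alpha,j)$-wall and a $(v;i,\alpha,j)$-wall.*

*Proof.* We prove the second statement. For $v=u$ all the estimates are uniform, which gives the first.

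Let $p=p_{\alpha,j-1}^{(i)}$ and $q=p_{\alpha,j}^{(i)}$, and put $x=u(p)$, $y=u(q)$. For large $j$, tameness gives $d_P(x,y)\ge\varepsilon2^{j-1}$.

For $a\in\Lambda_j^k$, the median $m(p,q,a)$ is $q$ if $a_i\in\{p_{\alpha,j},p_{\alpha,j+1}\}$, and is $p$ otherwise. Let $z$ run through the $2\cdot10^k$ indexed points $u(a),v(a)$. Put $z^*=y$ in the first case and $z^*=x$ in the second. By Lemma 8, parallelism and the coarse Lipschitz property of $m$,
$$d_P(m(x,y,z),z^*)=o(2^j).$$

Put $B=4(10M+K)$. We claim that some non-annular $Y$ satisfies
$$d_Y(x,y)\ge B\quad\text{and}\quad d_Y(m(x,y,z),z^*)\le\tfrac14d_Y(x,y)\ \text{ for all }z.$$
Otherwise, summing over non-annular $Y$,
$$\sum_Y[d_Y(x,y)]_B\le4\sum_z\sum_Y[d_Y(m(x,y,z),z^*)]_{B/4}.$$
By (F2) this gives $d_P(x,y)=o(2^j)$, a contradiction.

Let $h$ be the bisector of $(x,y)$ in such a $Y$. By (F5), $h(z)\ge B/4-K=10M$ if $z^*=y$, and $h(z)\le-10M$ if $z^*=x$. ∎

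**Lemma 12.** *Let $u$ be tame, $j\ge j_0$, and let $h$ be any $(u;i,\alpha,j)$-wall.*

*(a) If $h'$ is any $(u;i,\alpha,j+1)$-wall, then $h\prec_{8M}h'$.*

*(b) If $h'$ is any $(u;i,\beta,j)$-wall with $\beta\ne\alpha$, then $-h'\prec_{8M}h$.*

*Proof.* Choose a $(u;l,1,j)$-wall $w_l$ for each $l\ne i$. The signs of all these walls are prescribed on the image of $(\Lambda_j\cap\Lambda_{j+1})^k$, and show that $h$ and $h'$ cross every $w_l$. By $(\ast)$, the domains of $h$ and $h'$ are not disjoint.

Now apply Lemma 10(b) with $B=10M$. For (a), use the images of $o$, $p^{(i)}_{\alpha,j}$, $p^{(i)}_{\alpha,j+1}$. For (b), use the images of $p^{(i)}_{\beta,j}$, $o$, $p^{(i)}_{\alpha,j}$. ∎

### Proof of Proposition 9

For each $i$ fix a $(u;i,1,j_0)$-wall, and let $V_i(u)$ be its domain. These walls cross, so their domains are pairwise disjoint. Define the uniform constants
$$R=L2^{j_0+1},\qquad j_1=j_0+R+2 .$$

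Let $v$ be tame and $i$-parallel to $u$. Take $n>j_1$ large enough for the second part of Lemma 11. For $j_0\le j\le n$ and each $\alpha$, choose a $(u;i,\alpha,j)$-wall $h^\alpha_j$ and a $(v;i,\alpha,j)$-wall $g^\alpha_j$. Do this so that $h^\alpha_n=g^\alpha_n$, and so that $h:=h^1_{j_0}$ is the wall defining $V_i(u)$.

*Step 1: comparing the two families.* By Lemma 12, at every point where $h^\alpha_n\ge10M$ we have
$$h^\alpha_j,\ g^\alpha_j>8M\quad\text{and}\quad h^\beta_j,\ g^\beta_j<-8M\qquad(\beta\ne\alpha,\ j_0\le j\le n).\tag{1}$$

Choose a $(u;l,1,n)$-wall $w_l$ for each $l\ne i$. For each $\alpha$ and $l$, the set $\{h^\alpha_n\ge10M\}$ contains points with $w_l\ge10M$ and points with $w_l\le-10M$. By (1), every $h^\alpha_j$ and every $g^\alpha_j$ crosses every $w_l$. By $(\ast)$, no two walls from these two families have disjoint domains.

Put $e_\alpha=u(p^{(i)}_{\alpha,n})$. Then (1) holds at $e_\alpha$. Let $\{\alpha,\beta,\gamma\}=\{1,2,3\}$, and apply Lemma 10(b) to $(-h^\beta_j,g^\alpha_{j'})$ at the points $e_\beta,e_\gamma,e_\alpha$. We obtain, for all $j,j'$ and $\alpha\ne\beta$,
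$$\{h^\beta_j\ge-6M\}\cap\{g^\alpha_{j'}\ge-6M\}=\emptyset.\tag{2}$$

*Step 2: the wall $h$ takes both signs near both $u(o)$ and $v(o)$.* Put
$$x^+=u(p^{(i)}_{1,j_0}),\quad x^-=u(p^{(i)}_{2,j_0}),\quad y^+=v(p^{(i)}_{1,j_1}),\quad y^-=v(p^{(i)}_{2,j_0}).$$
By definition $\pm h(x^\pm)\ge10M$. By (2), $h(y^-)<-6M$, and $g^1_j(x^-)<-6M$ for all $j$.

Suppose $g^1_{j_1-1}(x^+)\ge0$. By Lemma 12(a), each of the $R+2$ walls $g^1_j$ with $j_0\le j<j_1$ is then non-negative at $x^+$. Each is negative at $x^-$ and is $K$-Lipschitz. So a geodesic from $x^-$ to $x^+$ meets all the sets $\{|g^1_j|\le M\}$. These sets are pairwise disjoint by Lemma 12(a). This contradicts $d(x^-,x^+)\le R$.

Hence $g^1_{j_1-1}(x^+)<0$, and so $g^1_{j_1}(x^+)<-8M$. Apply Lemma 10(b) to $(h,g^1_{j_1})$ at the points $e_2,x^+,e_1$. This gives $h\prec_{6M}g^1_{j_1}$, and therefore $h(y^+)>6M$.

*Step 3: conclusion.* The points $x^\pm$ lie within $L2^{j_1}$ of $u(o)$, and $y^\pm$ lie within $L2^{j_1}$ of $v(o)$. Put $D=2M+2KL2^{j_1}$.

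Suppose $d_Y(u(o),v(o))>D$. Then the bisector of $(u(o),v(o))$ in $Y$ is at most $-M$ at $x^\pm$ and at least $M$ at $y^\pm$. So it crosses $h$, and $Y$ is disjoint from $V_i(u)$ by Lemma 10(a). ∎

## 5. Twist lines map to twist lines

Let $H=\mathrm{Mod}^\pm(S)$, and let $f:H\to G$ be as in Theorem 1. For $x,z\in H$ put
$$\Delta_Y(x,z)=d_Y(f(x),f(xz)).$$
If $g$ commutes with $z$, then
$$|\Delta_Y(x,z)-\Delta_Y(xg,z)|\le2KL|g|.\tag{3}$$

For a multicurve $\tau$ in $S$, let $Z_\tau\cong\mathbb Z^{|\tau|}$ be the group generated by the Dehn twists about its curves. Let $\varphi(\tau)$ be the set of domains of $\Sigma$ to which $f(Z_\tau)$ has unbounded projection. Clearly $\varphi$ preserves inclusions.

Call $\tau$ **controlled** if there is a constant $D_\tau$ such that, for each $x\in H$, there is a set $\Phi_x$ of at most $|\tau|$ annuli with
$$\Delta_Y(x,z)\le D_\tau\quad\text{for all }z\in Z_\tau\text{ and }Y\notin\Phi_x .$$

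In this case
$$\Phi_x=\varphi(x\tau)\quad\text{and}\quad|\varphi(x\tau)|=|\tau|.$$
Indeed, $f$ is at most $N$-to-one and $Z_\tau$ has growth of degree $|\tau|$. So Lemma 5 forces $f(xZ_\tau)$ to have unbounded projection to $|\tau|$ annuli of $\Phi_x$. Also, $xZ_\tau=Z_{x\tau}x$ is at finite Hausdorff distance from $Z_{x\tau}$.

**Proposition 13.** *(a) We have $\xi(S)=\xi(\Sigma)$.*

*(b) Every efficient multicurve $\sigma$ of $S$ is controlled, and each $\varphi(x\sigma)$ is an efficient multicurve of $\Sigma$.*

*(c) Let $a$ lie inside a piece of $\sigma$. There is $D$ such that, for each $x\in H$ and $n\in\mathbb Z$, there are $k-1$ pieces of $\varphi(x\sigma)$ that are disjoint from every $Y$ with $\Delta_Y(x,T_a^n)>D$.*

*Proof.* Let $\sigma$ be any multicurve of $S$ whose complement consists of pairs of pants and $k=k(\Sigma)$ components $W_1,\dots,W_k$ of complexity one. One exists because $k\le k(S)$: add curves to an efficient multicurve. Put
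$$q=|\sigma|=\xi(S)-k\ge\xi(\Sigma)-k\ge1.$$
Once (a) is proved, these $\sigma$ are exactly the efficient multicurves.

In each $W_i$ choose two curves adjacent in the Farey graph. The squares of their twists freely generate a group $H_i$ that acts faithfully on the curves inside $W_i$. Identify the $i$-th copy of $\mathbb B$ with the positive words in these generators.

The $H_i$ commute with each other and with $Z_\sigma$, and $(t_1,\dots,t_k)\mapsto t_1\cdots t_k$ is injective. So the maps
$$F_x:\mathbb B^k\to G,\qquad F_x(t)=f(xt_1\cdots t_k),$$
are regular with constants independent of $x$. By Lemma 7, each $u_x=F_x\circ\iota$ is tame with probability at least $9/10$. We use the same random $\iota$ for all $x$. In particular, any three of the $u_x$ are simultaneously tame for some $\iota$.

We have $u_x(o)=f(x)$. If $z$ commutes with $H_i$, then $u_x$ and $u_{xz}$ are $i$-parallel.

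When $u_x$ is tame, let $\tau(u_x)$ be the set of domains disjoint from all the $V_i(u_x)$. By Lemma 4(b), it is a multicurve with at most $\xi(\Sigma)-k\le q$ curves. Proposition 9 gives a constant $D$ such that, for $z\in Z_\sigma$,
$$u_x,\ u_{xz}\text{ tame}\quad\Longrightarrow\quad E(x,z):=\{Y:\Delta_Y(x,z)>D\}\subset\tau(u_x).\tag{4}$$

Fix $x$. Consider the $(r+1)^q$ elements $z\in Z_\sigma$ with all exponents in $[0,r]$. By Markov's inequality, with probability at least $1-\frac1{10}-\frac15>0$, the map $u_x$ is tame and $u_{xz}$ is tame for at least half of these $z$. Fix such an $\iota$.

Suppose $|E(x,z)|\le q-1$ for all $z$ in this half. Apply Lemma 5 to each subset of $\tau(u_x)$ with at most $q-1$ elements. We get
$$\frac{(r+1)^q}{2N}\le C(r+1)^{q-1},$$
with $C$ independent of $r$ and $\iota$. This fails for large $r$. So some $z_0$ in this half has $|E(x,z_0)|=q$. By (4), $q\le\xi(\Sigma)-k$, which proves (a).

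Put $\Phi_x=E(x,z_0)$. For *every* $\iota$ making $u_x$ and $u_{xz_0}$ tame, (4) gives $\tau(u_x)=\Phi_x$. By Lemma 4(b), $\Phi_x$ is then efficient with pieces $V_i(u_x)$.

Given any $z\in Z_\sigma$, choose $\iota$ making $u_x,u_{xz_0},u_{xz}$ tame. Then (4) gives $E(x,z)\subset\Phi_x$. This proves (b).

For (c), say $a$ lies inside $W_1$. Choose $\iota$ making $u_x,u_{xz_0},u_{xT_a^n}$ tame. The twist $T_a$ commutes with $H_2,\dots,H_k$, so Proposition 9 applies for $i=2,\dots,k$. ∎

**Lemma 14.** *Let $\tau$ be controlled.*

*(a) Let $c\in\tau$, let $b$ be a curve crossing $c$, and put $g_n=T_c^nT_b$. There is $r$ such that, for every $x\in H$, some $n\in[0,r]$ has $\varphi(xg_n\tau)\ne\varphi(x\tau)$.*

*(b) Every sub-multicurve of $\tau$ is controlled.*

*Proof.* (a) The curve $T_b(c)$ crosses $c$, so the curves $g_n(c)$ are distinct. Hence so are the cosets $g_nZ_\tau$.

Suppose $\varphi(xg_n\tau)=\varphi(x\tau)$ for all $n\in[0,r]$. Passing through the points $x$, $xT_c^n$, $xg_n$, $xg_nz$ gives
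$$\Delta_Y(x,g_nz)\le2D_\tau+KL|T_b|\qquad(z\in Z_\tau,\ Y\notin\varphi(x\tau)).$$
Taking $n$ and the exponents of $z$ in $[0,r]$, we get $(r+1)^{|\tau|+1}$ distinct elements $g_nz$ of length $O(r)$. Lemma 5 gives $(r+1)^{|\tau|+1}\le C(r+1)^{|\tau|}$, with $C$ independent of $x$ and $r$. This bounds $r$.

(b) It suffices to treat $\tau\setminus\{c\}$. Choose $b$ crossing $c$ and disjoint from $\tau\setminus\{c\}$, and given $x$ take $n$ from (a). Then $g_n$ commutes with $Z_{\tau\setminus\{c\}}$. By (3), for $z$ in this group, $\Delta_Y(x,z)$ is uniformly bounded unless $Y\in\varphi(x\tau)\cap\varphi(xg_n\tau)$. This intersection has at most $|\tau|-1$ elements. ∎

For a controlled curve $a$, we regard $\varphi(a)$ as a curve of $\Sigma$.

**Lemma 15.** *If $a,b$ are distinct disjoint controlled curves, then $\varphi(a),\varphi(b)$ are distinct and disjoint.*

*Proof.* Put $y_{p,q}=f(T_a^pT_b^q)$ and $D=\max(D_a,D_b)$. Changing $p$ alone moves every projection other than that to $\varphi(a)$ by at most $D$. The same holds for $q$ and $\varphi(b)$. If $\varphi(a)=\varphi(b)$, Lemma 5 contradicts the quadratic growth of $\mathbb Z^2$.

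Now choose $p,q$ so that $d_{\varphi(a)}(y_{0,0},y_{p,0})$ and $d_{\varphi(b)}(y_{0,0},y_{0,q})$ both exceed $2M+2D$. The points $y_{0,0},y_{p,0},y_{0,q},y_{p,q}$ show that the two corresponding bisectors cross. Apply Lemma 10(a). ∎

**Proposition 16.** *Every curve of $S$ is controlled.*

*Proof.* Curves belonging to efficient multicurves are controlled, by Proposition 13(b) and Lemma 14(b). By Lemma 4, it remains to treat a curve $a$ inside a piece of an efficient multicurve $\sigma$, when $\xi(S)=\xi(\Sigma)\ge3$ is odd. By Lemma 15 and a comparison of cardinalities,
$$\varphi(y\sigma)=\{\varphi(yc):c\in\sigma\}\quad\text{for all }y\in H.$$

For each $c\in\sigma$, fix a curve $b$ crossing $c$ and disjoint from the other curves of $\sigma\cup\{a\}$. Given $x$, Lemma 14(a) provides $y_c=xg_n$, with $|g_n|$ uniformly bounded, such that $\varphi(y_c\sigma)\ne\varphi(x\sigma)$. This $g_n$ commutes with $T_a$ and fixes the curves of $\sigma\setminus\{c\}$. Hence
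$$\varphi(xc)\notin\varphi(y_c\sigma).\tag{5}$$

*Claim.* There is $D'$ such that, for all $x$ and $p$, at most one domain $Y$ has $\Delta_Y(x,T_a^p)>D'$, and any such $Y$ is an annulus.

Let $y$ range over $x$ and the $y_c$. By (3) and Proposition 13(c), we can choose $D'$ uniformly so that the following holds. For each $y$ there is a piece $V(y)$ of $\varphi(y\sigma)$ such that every $Y$ with $\Delta_Y(x,T_a^p)>D'$ is disjoint from all the other pieces.

The dual graph of $\varphi(y\sigma)$ is a tree, so each of its curves bounds one of those other pieces. Hence such a $Y$ is either a curve of $\varphi(y\sigma)$, or $V(y)$, or a curve inside $V(y)$.

If $Y$ were an odd curve, Lemma 4(d) would put it in every $\varphi(y\sigma)$, contradicting (5). So, again by Lemma 4(d), for every $y$ the domain $Y$ is $V(y)$ or a curve inside $V(y)$.

Choose $c$ with $\varphi(xc)\in\partial V(x)$. By (5), $V(y_c)\ne V(x)$. Two distinct curves inside a domain of complexity one fill it. So at most one curve lies inside both $V(x)$ and $V(y_c)$, and $Y$ must be this curve. This proves the claim.

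Finally, suppose $Y\ne Y'$ satisfy $\Delta_Y(x,T_a^p)>2D'$ and $\Delta_{Y'}(x,T_a^q)>2D'$. By the claim and the triangle inequality, both $\Delta_Y(xT_a^p,T_a^{q-p})$ and $\Delta_{Y'}(xT_a^p,T_a^{q-p})$ exceed $D'$. This contradicts the claim. So $a$ is controlled, with $D_a=2D'$. ∎

## 6. Proof of Theorem 1

By Lemma 15 and Proposition 16, $\varphi$ is a map of curve complexes $\mathcal C(S)\to\mathcal C(\Sigma)$ that sends edges to edges. We use three known results.

- Every edge-preserving self-map of $\mathcal C(S_{0,5})$ is an automorphism (Irmak [Ir]; see also [He]).
- The curve complex is connected for $\xi\ge2$ and simply connected for $\xi\ge3$ (Harer [Har]).
- For $\xi\ge2$, the homomorphism $\mathrm{Mod}^\pm(S)\to\mathrm{Aut}\,\mathcal C(S)$ has finite kernel and finite index image, and it is onto unless $S=S_{1,2}$. In this range the only isomorphisms between curve complexes of non-homeomorphic surfaces are $\mathcal C(S_{0,5})\cong\mathcal C(S_{1,2})$ and $\mathcal C(S_{0,6})\cong\mathcal C(S_{2,0})$ (Ivanov, Korkmaz, Luo; see [Lu]).

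Most cases of the next lemma are due to Hernández Hernández and Irmak; see [He]. We give a short deduction that covers all cases.

**Lemma 17.** *If $\xi(S)=\xi(\Sigma)=\xi\ge2$, every edge-preserving map $\varphi:\mathcal C(S)\to\mathcal C(\Sigma)$ is an isomorphism.*

*Proof.* The map is injective on simplices. For a multicurve $\tau$ with $e=\xi-|\tau|\ge1$, we show that $\varphi:\mathrm{Lk}(\tau)\to\mathrm{Lk}(\varphi\tau)$ is an isomorphism. The case $\tau=\emptyset$ is the lemma. Each link is the join of the curve complexes of the complementary components, where a component of complexity one contributes a discrete set.

Suppose first that $e=2$ and $S\setminus\tau$ has a component of complexity two. Then $\mathrm{Lk}(\tau)\cong\mathcal C(S_{0,5})$ contains a pentagon. So $\mathrm{Lk}(\varphi\tau)$ is not bipartite, and it too is isomorphic to $\mathcal C(S_{0,5})$. Irmak's theorem applies.

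If $e=1$, let $c\in\tau$ be a boundary curve of the component of complexity one. Then $\tau\setminus\{c\}$ falls under the first case, and $\mathrm{Lk}(\tau)$ is the link of $c$ in $\mathrm{Lk}(\tau\setminus\{c\})$.

For the remaining cases use induction on $e\ge2$. The map $\mathrm{Lk}(\tau)\to\mathrm{Lk}(\varphi\tau)$ is an isomorphism on each vertex link, so it is a covering of connected complexes. If $e=2$, the source is a complete bipartite graph. Any two of its vertices lie in a common closed star, so the covering is injective. If $e\ge3$, the target is simply connected, either by Harer's theorem or because it is the join of a connected complex and a non-empty one. ∎

This proves part 1 of Theorem 1.

Fix a finite filling set $\mathcal C_0$ of curves in $S$. Its pointwise stabiliser in $\mathrm{Aut}\,\mathcal C(S)$ is finite. Let $a\in\mathcal C_0$ and $x\in H$.

Since $f$ is at most $N$-to-one, only boundedly many of the points $f(xT_a^n)$ lie in a ball of given radius about $f(x)$. By (F2), there are therefore a uniformly bounded $n$ and a domain $Y$ with
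$$\Delta_Y(x,T_a^n)>\max(D_a,K).$$
As $a$ is controlled, $Y=\varphi(xa)$. Thus the domain $Y'=f(x)^{-1}\varphi(xa)$ satisfies $d_{Y'}(1,y)>K$ for some $y$ in a fixed ball of $G$. By (F2), such domains form a finite set $\mathcal C_1$, independent of $x$ and $f$.

Only finitely many isomorphisms $\mathcal C(S)\to\mathcal C(\Sigma)$ map $\mathcal C_0$ into $\mathcal C_1$. So there is a finite set $\mathcal F$ of isomorphisms, independent of $f$, with
$$f(x)^{-1}\circ\varphi\circ x\in\mathcal F\quad\text{for all }x\in H.\tag{6}$$

Identify the two curve complexes by a fixed isomorphism. The homomorphisms from $H$ and $G$ to their common automorphism group are quasi-isometries. By (6), $f$ corresponds, up to uniformly bounded error, to left multiplication by $\varphi$ in that group. This proves part 2.

If $S=\Sigma\ne S_{1,2}$, then $\varphi$ is induced by some $g\in H$. By (6), $f(x)^{-1}gx$ lies in a fixed finite subset of $H$. This proves part 3. ∎

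## 7. Proof of Theorem 2

Composing with quasi-isometries, we may replace $\mathrm{Mod}(S)$ by $H=\mathrm{Mod}^\pm(S)$. Let $u:H\to\Gamma$ be regular. Choose $L,N$ so that the set $\mathcal W$ of $(L,N)$-regular maps $\Gamma\to H$ is non-empty. This set is closed under pointwise limits and under composition with left translations of either group.

By Theorem 1, there is $D$ such that $w\circ u$ is a quasi-isometry with $D$-dense image for every $w\in\mathcal W$. Since $w$ is Lipschitz, $u$ is a quasi-isometric embedding. It remains to show that $u(H)$ is coarsely dense.

Call an integer $p\ge1$ *admissible* if for every $n$ there are $w_n\in\mathcal W$ and points $\gamma_{1,n},\dots,\gamma_{p,n}\in w_n^{-1}(B(1,D))$ at mutual distances at least $n$. The number 1 is admissible, and every admissible $p$ is at most $N|B(1,D)|$. Take $p$ maximal. After passing to a subsequence, for each $l\le p$ the maps $\gamma\mapsto w_n(\gamma_{l,n}\gamma)$ converge pointwise to some $w^l\in\mathcal W$.

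We claim that the preimages under $w^1$ of balls of radius $D$ have uniformly bounded diameter. Otherwise, given $r$, choose $\eta,\eta'$ at distance at least $r$ that $w^1$ maps into one ball $B(y,D)$. For $2\le l\le p$, the image of $w^l$ is $D$-dense, so there is $\eta_l$ with $w^l(\eta_l)\in B(y,D)$. For large $n$, the $p+1$ points
$$\gamma_{1,n}\eta,\quad\gamma_{1,n}\eta',\quad\gamma_{2,n}\eta_2,\quad\dots,\quad\gamma_{p,n}\eta_p$$
are at mutual distances at least $r$, and $y^{-1}w_n$ maps them into $B(1,D)$. So $p+1$ is admissible, a contradiction.

For each $\gamma\in\Gamma$ there is $x\in H$ with $w^1(u(x))\in B(w^1(\gamma),D)$. By the claim, $d(\gamma,u(x))$ is uniformly bounded. Hence $u$ is a quasi-isometry. The last assertion of Theorem 2 follows from quasi-isometric rigidity [Ha, BKMM]. ∎
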